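# The boundary of a character variety

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix a connected reductive group $G$ over $\mathbb C$ whose derived group $G'$ is simply connected, and integers $g\ge2$, $k\ge0$. Fix semisimple conjugacy classes $C_1,\dots,C_k$ with $C_1\cdots C_k\subset G'$, whose elements have Levi subgroups as centralizers. (For $GL_n$ the last condition is automatic.) Put

(a) $R=\{(a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_k)\in G^{2g}\times\prod_jC_j;\ [a_1,b_1]\cdots[a_g,b_g]x_1\cdots x_k=1\}$.

The character variety is the affine variety $M=R/\!/G$; let $d$ be its dimension. Let $M^s\subset M$ be the set of closed orbits whose stabilizer is the centre $Z_G$. Throughout we assume:

(b) *$R$ is irreducible, $M$ is normal with canonical singularities, and $M-M^s$ has codimension $\ge2$.*

This holds in the following two basic cases.

(c) $G=GL_n$ and $(C_1,\dots,C_k)$ is generic in the sense of [HLR11]. Then $M=M^s$ is smooth [HLR11] and connected [HLR13]. When $k=1$ and $C_1$ is a scalar primitive $n$-th root of unity, $M$ is the twisted character variety of a closed surface. Its $SL_n$ version is also smooth and connected [Mer15].

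(d) $k=0$ and $G$ is arbitrary. For semisimple $G$, the variety $R$ is irreducible [Li93] and $M$ has symplectic, hence canonical, singularities [HSS24]. Points outside $M^s$ come from centralizers of noncentral semisimple elements, and a dimension count gives codimension $\ge2$. For reductive $G$, the variety $M$ is a free finite quotient of the product of a torus and the character variety of $G'$.

**0.2.** For a divisorial log terminal (dlt) pair $(X,D)$ with $D$ reduced, let $\mathcal D(D)$ be the dual complex, which has one cell for each stratum of $D$ [FKX17]. If $M$ is smooth and $D$ is the boundary of a simple normal crossing compactification of $M$, the homotopy type of $\mathcal D(D)$ depends only on $M$ [P13].

Katzarkov, Noll, Pandit and Simpson conjectured that this homotopy type is that of $S^{d-1}$ [KNPS15], [Si16]. This is the *homotopy type conjecture*, also called the weak geometric P=W conjecture. A companion conjecture asks for a log Calabi–Yau compactification of $M$; see [W20], [MMS22]. We prove both in the setting of 0.1.

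**Theorem 0.3.** (a) *There is a projective dlt pair $(X,D)$ with $D$ reduced and $K_X+D\sim0$, together with a crepant projective birational morphism $X-D\to M$. If $M$ is smooth, then $X-D=M$.*

(b) *For every pair as in* (a), *$\mathcal D(D)$ is homeomorphic to $S^{d-1}$.*

(c) *If $M$ is smooth, the dual complex of every simple normal crossing compactification of $M$ is homotopy equivalent to $S^{d-1}$.*

**0.4.** The closest earlier result known to me is due to Su [Su23]. It gives the homotopy type conjecture in case 0.1(c), in any genus, provided that some $C_j$ is regular. That condition excludes closed surfaces.

For $SL_2$, see [Si16] for punctured spheres, [AFF25] for closed surfaces, and [W20] for the log Calabi–Yau property of surfaces with boundary. Closed surfaces of genus one are treated in [MMS22]. In case 0.1(c), the curious hard Lefschetz theorem of [Mel19] gives the rational homology of the dual complex.

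Theorem 0.3 needs no regular class and no restriction on the rank or type of $G$. It does not cover $g\le1$. The full conjecture of [KNPS15] also compares the sphere with the sphere at infinity of the Hitchin base, and that comparison is not addressed here.

**0.5.** The method comes from Lusztig [L21, 1.1, 1.4], which goes back to [L79]. For a regular semisimple element $t$, the map $u\mapsto t^{-1}u^{-1}tu$ is an automorphism of a maximal unipotent subgroup normalized by $t$, viewed as a variety. Lusztig uses this to remove $t$ from an equation restricted to a Bruhat cell. Mellit [Mel19] and Su use the same map at a puncture with regular monodromy.

We apply it to the monodromy along a nonseparating curve, which is generically regular semisimple even when there is no puncture. Diagonalizing this monodromy gives a covering of $M$ whose group is the Weyl group $W$. Lusztig's map shows that the covering is birational to a torus, and its Jacobian cancels the one in the Weyl integration formula. The boundary of $M$ is then the quotient of a sphere by $W$, and we identify the action.

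Several other ingredients have precedents. Cutting along curves is used in [Si16]. The coordinates of §1 are of the kind found in [D85], [FG06], [Mel19]. The Weyl group action on flags at a puncture is studied in [GS19]. The passage to a finite quotient of a sphere follows the genus one case in [MMS22].

**0.6.** Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups. Let $T_*$ be the set of regular elements of $T$, and put $T'=T\cap G'$ and $\mathfrak t=X_*(T)\otimes\mathbb R$. Let $w_0\in W$ be the longest element. The half sum $\rho$ of the positive roots is a character of $T'$, and $\rho(h\,w_0(h)^{-1})=(2\rho)(h)$ for $h\in T$. We write $[a,b]=aba^{-1}b^{-1}$.

If $x$ runs through a group or a class $C_j$, then $dx$ denotes an invariant volume form. Equalities between volume forms are understood up to a nonzero constant.

The left side of the equation in 0.1(a) is a map to $G'$, smooth at the points above $M^s$. Divide $\prod da_i\,db_i\prod dx_j$ by the invariant form of $G'$, and then by the invariant form along the orbits of $G/Z_G$. The result is a nowhere vanishing $d$-form $\Omega$ on $M^s$. By 0.1(b), its divisor on $M$ is zero.

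**0.7.** Let $\omega\neq0$ be a differential form of top degree of a function field $K$ over $\mathbb C$. Consider prime divisors $E$ on normal models of $K$. We call $\omega$ *logarithmic* if $\operatorname{ord}_E\omega\ge-1$ for all $E$.

Give the set of real valuations of $K$, trivial on $\mathbb C$, the topology of pointwise convergence. Let $Sk(K,\omega)$ be the closure of the set of valuations $\lambda\operatorname{ord}_E$ with $\lambda\ge0$ and $\operatorname{ord}_E\omega=-1$. We use three standard facts; see [KM98, 5.20], [KX16], [MMS22].

(a) If $\tilde E$ lies over $E$ in a finite extension, with ramification index $e$, then $\operatorname{ord}_{\tilde E}\omega+1=e(\operatorname{ord}_E\omega+1)$.

(b) If $(X,D)$ is a projective dlt pair and $\operatorname{div}\omega=-D$, then $Sk(\mathbb C(X),\omega)$ is the cone over $\mathcal D(D)$.

(c) The invariant form of a torus $\mathsf A$ is logarithmic. Its $Sk$ is $N_{\mathsf A}=X_*(\mathsf A)\otimes\mathbb R$, where $n$ corresponds to the valuation
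$$v_n\Big(\sum c_\chi\chi\Big)=\min_{c_\chi\ne0}\langle\chi,n\rangle.$$

In particular, a birational automorphism of $\mathsf A$ preserving the invariant form up to sign acts on $N_{\mathsf A}$ by a homeomorphism which commutes with $\mathbb R_{>0}$.

**Proposition 0.8.** *There is a torus $\mathsf A$ with a birational action of $W$, and a $W$-equivariant surjective homomorphism $t:\mathsf A\to T$ with connected kernel, having the following properties.*

(a) *$\mathbb C(\mathsf A)^W=\mathbb C(M)$. The rational map $\mathsf A\dashrightarrow M$ is a morphism on $t^{-1}(T_*)$, and there $b_1$ is conjugate to $t$.*

(b) *The pullback of $\Omega$ is an invariant form on $\mathsf A$.*

**Proposition 0.9.** *There is a real vector space $V$ and a homeomorphism $N_{\mathsf A}\to\mathfrak t\oplus\mathfrak t\oplus V$ commuting with $\mathbb R_{>0}$ and with $W$. Here $W$ acts in the usual way on each copy of $\mathfrak t$ and trivially on $V$.*

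## 1. Coordinates on Bruhat cells

**1.1.** For each simple root $\alpha_i$ choose root homomorphisms $e_i,f_i$ into $U,U^-$ and a representative $\dot s_i$ such that

(a) $e_i(z)\dot s_i=f_i(1/z)\,\alpha_i^\vee(z)\,e_i(-1/z)$ for $z\ne0$.

Products along reduced words define representatives $\dot w$ for $w\in W$. Put $U_w=U\cap\dot wU^-\dot w^{-1}$.

Each $p\in Bw_0B$ is uniquely of the form $u\,\dot w_0\,h(p)\,r(p)$ with $u,r(p)\in U$ and $h(p)\in T$. The invariant form of $G$ has the following expressions.

(b) It is $(2\rho)(h)\,du\,dh\,du'$ in the coordinates $u\dot w_0hu'$, and $du\,du^-dh$ in the coordinates $uu^-\dot w_0h$.

(c) It is $(2\rho)(h)^{-1}du\,dh\,du^-$ in the coordinates $uhu^-$. The same formula holds for $G'$, with $h\in T'$.

**1.2.** Let $w=s_{i_1}\cdots s_{i_m}$ be a reduced word and let $r\in U$.

(a) *There is an open immersion $(\mathbb C^*)^m\to U_w$, $z\mapsto y$, depending algebraically on $r$, with $dy=dz_1\cdots dz_m$ and with the following property. If $p\in Bw_0B$ and $r(p)=r$, then $py\dot w\in Bw_0B$ and*
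$$h(py\dot w)=h(p)\prod_j\alpha_{i_j}^\vee(z_j).$$

Write $y\dot w=e_{i_1}(c_1)\dot s_{i_1}\cdots e_{i_m}(c_m)\dot s_{i_m}$. The $c_j$ are affine coordinates on $U_w$. Let $p_j$ be the product of $p$ with the first $j$ factors $e_{i}(c)\dot s_{i}$.

Suppose that $p_{j-1}\in Bw_0B$, and put $i=i_j$. We can write $r(p_{j-1})e_i(c_j)=e_i(z_j)u$, where $u\in U$ and $\dot s_i^{-1}u\dot s_i\in U$. Here $z_j$ is the sum of $c_j$ and the $\alpha_i$-coordinate of $r(p_{j-1})$. If $z_j\ne0$, then 1.1(a) gives $p_j\in Bw_0B$ and
$$h(p_j)=h(p_{j-1})\alpha_i^\vee(z_j),\qquad r(p_j)=e_i(-1/z_j)\,\dot s_i^{-1}u\dot s_i.$$
By induction, $z_j-c_j$ is a regular function of $r$ and $z_1^{\pm1},\dots,z_{j-1}^{\pm1}$. The change of variables is therefore triangular, and (a) follows. The construction also gives:

(b) *Conjugating $r$ and $y$ by $\tau\in T$ multiplies $z_j$ by $(s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j})(\tau)$.*

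**1.3.** Put $\Xi=G^{2g-2}\times\prod_jC_j$, and define $c:\Xi\to G'$ by
$$c(\xi)=[a_2,b_2]\cdots[a_g,b_g]\,x_1\cdots x_k.$$
This map is surjective, because $g\ge2$ and every element of $G'$ is a commutator [R64]. We express its factors through elements $y\dot w$ as in 1.2.

For a commutator, take $a=u_1\dot w_0h_1u_2$ and $b=u_3\dot w_0h_2u_4$. Put
$$y_0=u_1,\qquad y_1=u_2u_3,\qquad y_2=u_4u_2^{-1},\qquad y_3=u_1^{-1}u_4^{-1}.$$
These determine $u_1,u_4,u_2,u_3$ in turn, by translations. With $\epsilon=\dot w_0^{-2}\in T$ we have

(a) $[a,b]=(y_0\dot w_0)\,h_1\,(y_1\dot w_0)\,h_2\,(y_2\dot w_0)\,\epsilon w_0(h_1)^{-1}\,(y_3\dot w_0)\,\epsilon w_0(h_2)^{-1}\,u_3^{-1}$,

and $da\,db=(2\rho)(h_1h_2)\,dh_1\,dh_2\,dy_0\,dy_1\,dy_2\,dy_3$.

For a class $C_j$, choose $s\in C_j\cap T$ whose centralizer $L$ is a standard Levi subgroup. Let $w$ be the shortest element of $w_0W_L$. Then $U_{w^{-1}}$ is the unipotent radical of $LU$, and $u\mapsto s^{-1}usu^{-1}$ is an automorphism of this variety. Hence

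(b) $x=(y\dot w)\,s\,(y'\dot w^{-1})\,y^{-1}$, with $y\in U_w$ and $y'\in U_{w^{-1}}$,

parametrizes an open subset of $C_j$. This subset is an affine space, so $dx=dy\,dy'$. The element $\dot w^{-1}$ differs from the chosen representative of $w^{-1}$ by a constant in $T$.

Let $\Xi^\circ\subset\Xi$ be the open set on which all these coordinates are defined. It is stable under conjugation by $B$. Let $\Xi^1\subset\Xi^\circ$ be the locus where the variable $y_0$ of the first commutator equals $1$. The map $(u,\xi^1)\mapsto u\xi^1u^{-1}$ is an isomorphism $U\times\Xi^1\to\Xi^\circ$, and $d\xi=du\,d\xi^1$.

**1.4.** On $\Xi^1$ the word for $c$ begins with $\dot w_0$. Every later factor is of one of three kinds:

- $y\dot w$, with $y\in U_w$ a new variable;
- an element of $T$;
- an element of $U$ depending on variables that have already occurred.

Right multiplication by $T$ or $U$ preserves $Bw_0B$. In the first case it multiplies $h$ by the given element, and in the second it leaves $h$ unchanged.

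Apply 1.2 to the factors of the first kind, from left to right. We obtain an open subset $\mathsf S^1\subset\Xi^1$ which is a torus. Its coordinates are the various $z$ and the variables $h_1,h_2$ of the commutators, and $c(\mathsf S^1)\subset Bw_0B$. Now apply 1.2 once more, to the last factor in
$$c(u\xi^1u^{-1})\,\dot w_0=u\cdot c(\xi^1)\cdot(u^{-1}\dot w_0).$$
This gives an open subset $\mathsf S=\mathsf S^1\times(\mathbb C^*)^{l(w_0)}$ of $\Xi$, on which $c\,\dot w_0\in Bw_0B$.

Thus $c(\xi)\in U\delta(\xi)U^-$ for $\xi\in\mathsf S$, where $\delta(\xi)\in T'$ is given by

(a) $w_0(\delta)=h(c\,\dot w_0)=\text{const}\cdot\prod h\,w_0(h)^{-1}\cdot\prod\alpha_{i}^\vee(z)$.

The first product runs over the $2g-2$ variables $h$. The second runs over all the variables $z$, each with its simple coroot.

Let $\omega_{\mathsf S}$ be the invariant form of $\mathsf S$. We have $d\xi=\prod(2\rho)(h)\,dh\prod dz$, and $\rho(\alpha_i^\vee(z))=z$. So (a) gives

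(b) $d\xi=\rho(\delta)^{-1}\omega_{\mathsf S}$.

Conjugation by $\tau\in T$ multiplies each $h$ by $w_0(\tau)\tau^{-1}$. By 1.2(b) it multiplies each $z$ by the value of a root at $\tau$, and all positive roots occur among the last $l(w_0)$ coordinates. Therefore:

(c) *$T$ acts on $\mathsf S$ by translations, through a homomorphism with kernel $Z_G$.*

Every simple coroot occurs in (a) among the last $l(w_0)$ coordinates. The simple coroots form a basis of $X_*(T')$, since $G'$ is simply connected. Therefore:

(d) *For $\delta_0\in T'$, the equation $\delta=\delta_0$ expresses $\dim T'$ of the last $l(w_0)$ coordinates as monomials in $\delta_0$ and the remaining coordinates.*

Finally we need the following statement, for every value of $\delta_0$.

(e) *The map $c:\delta^{-1}(\delta_0)\to U\delta_0U^-$ is dominant.*

The locus where $c:\Xi\to G'$ is smooth is dense, open and stable under conjugation. So it contains a point $\xi^1\in\mathsf S^1$ and all its $U$-conjugates. By (d), one of these conjugates lies in $\delta^{-1}(\delta_0)$. The map in (e) is smooth at that point, by base change, and so it is dominant.

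## 2. Proof of Proposition 0.8

**2.1.** Put $a=b_1$ and $b=a_1$, so that
$$R=\{(\xi,a,b)\in\Xi\times G\times G;\ c(\xi)=[a,b]\}.$$
Let $\tilde R=\{(\xi,t,b)\in R;\ t\in T_*\}$. The open subset of $R$ where $a$ is regular semisimple is $G\times^{N(T)}\tilde R$.

For $t\in T$ write $t^*=w_0(t)$. Suppose that $b=uu^-\dot w_0h$ lies in the open Bruhat cell, and put
$$\xi'=u^{-1}\xi u,\qquad v=u^{-1}tut^{-1},\qquad v^-=t^*u^-(t^*)^{-1}(u^-)^{-1}.$$
Conjugating the equation $c(\xi)=[t,b]$ by $u^{-1}$ turns it into

(a) $c(\xi')=v\cdot t(t^*)^{-1}\cdot v^-$.

This is where Lusztig's map enters. For $t\in T_*$, the maps $u\mapsto v$ and $u^-\mapsto v^-$ are automorphisms of the varieties $U$ and $U^-$. Each is triangular in root coordinates, with Jacobian $\pm J(t)$, where
$$J(t)=\prod_{\alpha>0}(\alpha(t)-1).$$
So (a) can be solved for $u,u^-$ exactly when $c(\xi')\in Ut(t^*)^{-1}U^-$, and then the solution is unique. There is no condition on $h$.

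Put
$$\mathsf Q=\{(\xi',t)\in\mathsf S\times T;\ \delta(\xi')=t(t^*)^{-1}\}.$$
We have identified an open subset $\tilde R^\circ$ of $\tilde R$ with $\{(\xi',t,h)\in\mathsf Q\times T;\ t\in T_*\}$. By 1.4(d), $\mathsf Q$ is a coset of a subtorus, and $t:\mathsf Q\to T$ is surjective with connected fibres.

Conjugation by $\tau\in T$ fixes $t$, multiplies $h$ by $w_0(\tau)\tau^{-1}$, and acts on $\xi'$ as in 1.4(c). Define
$$\mathsf A=(\mathsf Q\times T)/T,\qquad \mathsf A'=\mathsf Q/T.$$
After choosing an origin above $t=1$, these are tori. We have an exact sequence

(b) $1\to T\to\mathsf A\to\mathsf A'\to1$,

in which the subtorus $T$ acts by $b\mapsto bz$, $z\in T$. The homomorphism $t$ factors through $\mathsf A'$, and its kernels in $\mathsf A$ and $\mathsf A'$ are connected. There is a morphism from $t^{-1}(T_*)=\tilde R^\circ/T$ to $M$.

**2.2.** We compute the pullback of $\Omega$ along this morphism, by collecting four factors.

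First, the Weyl integration formula replaces $da$ by $dt$ and the form on $G/T$, with the factor
$$\prod_{\alpha}(1-\alpha(t))=\pm(2\rho)(t)^{-1}J(t)^2.$$

Second, by 1.1(b) and 2.1,
$$db=du\,du^-dh=J(t)^{-2}\,dv\,dv^-dh.$$
Replacing $\xi$ by $\xi'$ changes neither $d\xi$ nor the invariant form of $G'$ by which we divide.

Third, write $c(\xi')=v_1\,\delta\,v_1^-$. The equation 2.1(a) consists of the three equations $v_1=v$, $v_1^-=v^-$ and $\delta=t(t^*)^{-1}$. By 1.1(c), division by the form of $G'$ removes $dv\,dv^-$, divides by the invariant form of $T'$, and contributes the factor $(2\rho)(\delta)$.

Fourth, $d\xi'=\rho(\delta)^{-1}\omega_{\mathsf S}$ by 1.4(b).

On $\mathsf Q$ we have $\rho(\delta)=(2\rho)(t)$. The product of the four factors is therefore
$$(2\rho)(t)^{-1}J(t)^2\cdot J(t)^{-2}\cdot(2\rho)(\delta)\cdot\rho(\delta)^{-1}=1.$$
What remains is $\omega_{\mathsf S}\,dt\,dh$, divided by the invariant forms of $T'$ and $T/Z_G$. This is an invariant form on $\mathsf A$, as asserted in 0.8(b).

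**2.3.** To study the action of $W$ we must also allow nonregular $t$. Let $Y$ be the variety of all $(\xi,x,x',B_1,B_2)$ such that:

- $\xi\in\Xi$, and $B_1,B_2$ are Borel subgroups;
- $x\in B_1$ and $x'\in B_2$ have the same image $t$ under the canonical maps $B_i\to T$;
- $c(\xi)=x\,x'^{-1}$.

The group $G$ acts on $Y$ by conjugation. Given $(\xi',t)\in\mathsf Q$, define $v,v^-$ by 2.1(a). Then
$$(\xi',\ vt,\ (v^-)^{-1}t^*,\ B,\ B^-)$$
is a point of $Y$. This identifies $Y^\circ=G\times^T\mathsf Q$ with a smooth irreducible open subset of $Y$, whose quotient by $G$ is $\mathsf A'$.

Let $Y_{reg}\subset Y$ be the open set where $x$ and $x'$ are regular in the sense of Steinberg, not necessarily semisimple. For regular $x$, the choice of a Borel subgroup containing $x$ is equivalent to the choice of $t\in T$ with the same image as $x$ in $T/W$. More precisely, the variety of such pairs is $G_{reg}\times_{T/W}T$; see [St65]. So $W$ acts on $Y_{reg}$ by moving $t$ and keeping $\xi,x,x'$ fixed. This action commutes with $G$.

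Regular elements are dense in $Ut$ and in $U^-t^*$, for every $t\in T$. By 1.4(e) we obtain:

(a) *For every $t\in T$, the set $Y^\circ\cap Y_{reg}$ has a point above $t$.*

If $\alpha$ is a root and $\alpha(t)=1$, then $s_\alpha t=t$. Hence:

(b) *$s_\alpha$ fixes every point of $Y_{reg}$ at which $\alpha(t)=1$.*

**2.4.** Define $\pi:\tilde R\to Y_{reg}$ by
$$\pi(\xi,t,b)=(\xi,\ t,\ btb^{-1},\ B,\ bBb^{-1}).$$
Then $\pi^{-1}(Y^\circ)=\tilde R^\circ$, and $G\cdot\pi(\tilde R)$ is the part of $Y$ above $T_*$. Conjugation by $\dot w$ on $\tilde R$ corresponds, modulo $G$, to the action of $w$ on $Y_{reg}$.

Let $s$ be a simple reflection. By 2.3(a),(b), $s$ fixes a point of $Y^\circ\cap Y_{reg}$. So $Y^\circ\cap s(Y^\circ\cap Y_{reg})$ is a nonempty open subset of $Y^\circ$, and it has a point above $T_*$. It follows that $\tilde R^\circ$ meets its conjugate by $\dot s$.

The closure of $\tilde R^\circ$ is thus an $N(T)$-stable irreducible component of $\tilde R$. Since $G\times^{N(T)}\tilde R$ is irreducible, $\tilde R^\circ$ is dense in $\tilde R$. Consequently $W$ acts on $\mathbb C(\tilde R)^T=\mathbb C(\mathsf A)$, compatibly with $t$, and
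$$\mathbb C(\mathsf A)^W=\mathbb C(\tilde R)^{N(T)}=\mathbb C(R)^G=\mathbb C(M).$$
The proof of Proposition 0.8 is complete.

## 3. Proof of Proposition 0.9

**3.1.** Write $N=N_{\mathsf A}$ and $N'=N_{\mathsf A'}$. By 2.1(b), $N'=N/\mathfrak t$. The action of $W$ normalizes the action $b\mapsto bz$ of $T$, and induces the usual action on $z\in T$. So $W$ acts on $\mathbb C(\mathsf A')$.

The invariant form $\Omega'$ of $\mathsf A'$ is the contraction of $\Omega$ with a basis of the vector fields of this $T$-action. Hence $w^*\Omega'=\pm\Omega'$. By 0.7, $W$ acts on $N$ and on $N'$.

The projection $N\to N'$, written $n\mapsto n'$, is restriction of valuations. So is the linear surjection $\ell:N'\to\mathfrak t$ induced by $t$. Both maps are therefore $W$-equivariant. We also have:

(a) *$w(n+\sigma)=w(n)+w(\sigma)$ for $n\in N$, $\sigma\in\mathfrak t$, $w\in W$.*

Indeed, let $\chi$ be a character of $\mathsf A$, with restriction $\bar\chi$ to the subtorus $T$. The rational function $w^{-1}\chi$ is a $T$-eigenfunction with eigenvalue $w^{-1}\bar\chi$. So it equals $f\chi_1$, where $f\in\mathbb C(\mathsf A')$ and $\chi_1$ is a character restricting to $w^{-1}\bar\chi$. Then
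$$\langle\chi,w(n)\rangle=v_{n'}(f)+\langle\chi_1,n\rangle.$$
Replacing $n$ by $n+\sigma$ adds $\langle\bar\chi,w(\sigma)\rangle$ to the right side, which gives (a).

Choose a linear projection $\tau_0:N\to\mathfrak t$ and put
$$\tau(n)=|W|^{-1}\sum_{w\in W}w^{-1}\tau_0(w(n)).$$
This map is continuous and commutes with $W$ and $\mathbb R_{>0}$. By (a), $\tau(n+\sigma)=\tau(n)+\sigma$. Consequently:

(b) *$n\mapsto(\tau(n),n')$ is a homeomorphism $N\to\mathfrak t\times N'$ commuting with $W$ and $\mathbb R_{>0}$.*

**3.2.** Let $\alpha$ be a simple root and let $s=s_\alpha$. The main point of this section is the following.

(a) *$s$ fixes every $n'\in N'$ with $\alpha(\ell(n'))=0$.*

Let $y$ be the primitive character of $T$ of which $\alpha$ is a positive multiple. Its pullback to $\mathsf A'$ is primitive, because $t$ has connected kernel. Complete it to a basis $y,q_2,\dots,q_m$ of the characters of $\mathsf A'$. We have $s^*y=y^{-1}$.

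By 2.3(a),(b), the birational automorphism $s$ of $\mathsf A'$ is defined at the generic point of the divisor $\{y=1\}$, and is the identity on this divisor.

Put $\eta=(y-1)/(y+1)$, so that $s^*\eta=-\eta$. The functions $\eta,q_2,\dots,q_m$ identify $\mathbb C(\mathsf A')$ with the function field of a second torus $\mathsf A''$. Its invariant form is
$$\Omega''=\frac{2y}{y^2-1}\,\Omega'.$$
Thus $s^*\Omega''=\pm\Omega''$, and $s$ acts as an involution of $N_{\mathsf A''}=\mathbb R^m$.

Write $s^*q_j=P_j/Q_j$, where $P_j,Q_j$ are polynomials in $\eta,q_2^{\pm1},\dots,q_m^{\pm1}$ and $Q_j|_{\eta=0}\ne0$. Since $s$ is the identity on $\{\eta=0\}$, we have
$$P_j|_{\eta=0}=q_j\,Q_j|_{\eta=0}.$$
Let $n=(n_1,\dots,n_m)\in N_{\mathsf A''}$, with $|n_j|<1$ for $j\ge2$ and $n_1$ sufficiently large. Then $v_n(P_j)$ and $v_n(Q_j)$ are computed by the terms not involving $\eta$. Hence $v_n(s^*q_j)=n_j$. Also $v_n(s^*\eta)=n_1$. So $s$ is the identity on a nonempty open subset of $\mathbb R^m$.

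By Newman's theorem [N31], a homeomorphism of finite order of a connected manifold which fixes a nonempty open set pointwise is the identity. So $s$ fixes all of $N_{\mathsf A''}$.

Finally, the valuations in $N_{\mathsf A''}$ with $n_1=0$ are precisely the valuations in $N'$ which vanish on $y$. Both consist of the valuations that are trivial on $\mathbb C(y)=\mathbb C(\eta)$ and monomial in $q_2,\dots,q_m$ over this field. So (a) holds.

**3.3.** Let $V=\ker\ell$. Choose a linear identification $N'=\mathfrak t\oplus V$ under which $\ell$ is the first projection. Let $\mathfrak t^+$ be the closed dominant chamber.

The stabilizer in $W$ of $\lambda\in\mathfrak t^+$ is generated by simple reflections. By 3.2(a) it fixes $(\lambda,e)\in N'$ for every $e\in V$. So we may define
$$\psi:\mathfrak t\oplus V\to N',\qquad \psi(w\lambda,e)=w\cdot(\lambda,e)\quad(\lambda\in\mathfrak t^+,\ w\in W).$$
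For each $w$, this map is a homeomorphism from $w\mathfrak t^+\times V$ onto $\ell^{-1}(w\mathfrak t^+)$, and it preserves the projection to $\mathfrak t$. These finitely many closed sets cover the two spaces, so $\psi$ is a homeomorphism.

It commutes with $\mathbb R_{>0}$ and with $W$, where $W$ acts on the source through $\mathfrak t$ alone. Combining this with 3.1(b) gives Proposition 0.9.

## 4. Proof of Theorem 0.3

**4.1.** By 0.8 and 0.7(a),(c), the form $\Omega$ of $\mathbb C(M)$ is logarithmic. Moreover, the rational points of $N$ restrict to nonnegative multiples of the valuations $\operatorname{ord}_E$ with $\operatorname{ord}_E\Omega=-1$, and every such $E$ arises in this way.

(a) *Let $f\in\mathbb C[M]$ satisfy $\operatorname{ord}_Ef\ge0$ whenever $\operatorname{ord}_E\Omega=-1$. Then $f$ is constant.*

We may assume $f\ne0$. By continuity, $v_n(f)\ge0$ for all $n\in N$. Write $\mathsf A=T\times\mathsf A_1$, with $t$ the first projection. By 0.8(a), $f$ is regular on $T_*\times\mathsf A_1$. So $f=\sum_\chi f_\chi(t)\chi$, a finite sum over characters of $\mathsf A_1$. For $n=(\lambda,n_1)$,
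$$v_n(f)=\min_\chi\big(v_\lambda(f_\chi)+\langle\chi,n_1\rangle\big).$$
This is nonnegative for all $n_1$, so only the trivial character occurs. Thus $f$ is the pullback of a rational function $f_0$ on $T/W$, along the map $R\to T/W$ given by $a$.

That map is surjective: take $a$ arbitrary, $b=1$, and $\xi$ with $c(\xi)=1$. If $f_0$ had a pole, there would be a point of $T/W$ where $1/f_0$ is regular and zero. The identity $f\cdot(1/f_0)=1$ would fail at a point of $R$ above it.

So $f_0$ is a Laurent polynomial on $T$ with $v_\lambda(f_0)\ge0$ for all $\lambda\in\mathfrak t$. Such a polynomial is constant, which gives (a).

**4.2.** By a *model* we mean a projective dlt pair $(X,D)$, with $D$ reduced, together with a crepant projective birational morphism $X-D\to M$. For a model put $F=\operatorname{div}\Omega+D$. Then $F\sim K_X+D$. The divisor $F$ is supported on $D$ by crepancy, and it is effective because $\Omega$ is logarithmic.

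(a) *If $K_X+D$ is semiample, then $F=0$.*

Let $E$ be a divisor over $X$ with $\operatorname{ord}_E\Omega=-1$. The log discrepancy of $(X,D)$ at $E$ is $-\operatorname{ord}_EF$. It is nonnegative, so $\operatorname{ord}_EF=0$.

Now let $f\in H^0(X,mF)$, with $mF$ Cartier and base point free. Then $f$ is regular on $X-D$, hence on $M$, and $\operatorname{ord}_Ef\ge0$ for all $E$ as above. By 4.1(a), $f$ is constant. A base point free effective divisor with only constant sections is zero, so (a) holds.

**4.3.** We now prove 0.3(b). Let $(X,D)$ be as in 0.3(a). By 4.2(a), $\operatorname{div}\Omega=-D$. By 0.7(b), $Sk(\mathbb C(M),\Omega)$ is the cone over $\mathcal D(D)$.

By 4.1 and continuity, restriction of valuations maps $N$ into this cone, with dense image. A nontrivial valuation stays nontrivial on a subfield of finite index. So we get a continuous map
$$(N-0)/\mathbb R_{>0}\to\mathcal D(D).$$
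It is surjective, because the source is compact and the image is dense. Its fibres are the $W$-orbits, because the extensions of a valuation to a Galois extension are conjugate. By Proposition 0.9,
$$\mathcal D(D)\cong\big((\mathfrak t_{\mathbb C}\oplus V)-0\big)\big/(W\times\mathbb R_{>0}),$$
where $\mathfrak t_{\mathbb C}=\mathfrak t\oplus\mathfrak t$ is the complexification.

By Chevalley's theorem, basic homogeneous invariants give a homeomorphism $\mathfrak t_{\mathbb C}/W\cong\mathbb C^{\dim T}$. Hence $(\mathfrak t_{\mathbb C}\oplus V)/W$ is homeomorphic to $\mathbb R^d$, with $\mathbb R_{>0}$ acting diagonally with positive weights. Each nonzero orbit meets the unit sphere exactly once. So $\mathcal D(D)\cong S^{d-1}$.

**4.4.** It remains to run the minimal model program. We first construct a starting point.

(a) *There is a $\mathbb Q$-factorial model $(X,D)$ and an effective, big, semiample divisor $H$ with support $D$, such that $K_X+D+H$ is nef. If $M$ is smooth, we can take for $(X,D)$ a simple normal crossing compactification of $M$.*

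Let $\bar M$ be the closure of $M$ in a projective space, with hyperplane at infinity $H_\infty$.

Suppose that $M$ is smooth. Resolve $(\bar M,H_\infty)$ by blowing up centres above $H_\infty$. A large multiple of the pullback of $H_\infty$, minus a suitable effective exceptional divisor, is ample and has support $D$. We take for $H$ a large multiple of it.

In general, take a log resolution of $(\bar M,H_\infty)$, and let $D$ be the reduced preimage of $H_\infty$. Run a $(K+D)$-minimal model program over $\bar M$. Subtracting from $D$ a small multiple of the pullback of $H_\infty$ makes the pair klt and does not change the program. So by [BCHM10] we reach a $\mathbb Q$-factorial dlt pair $(X,D)$ with $K_X+D$ nef over $\bar M$.

Above $M$, the divisor of $\Omega$ is exceptional and relatively nef. It is also effective, since $M$ has canonical singularities. By the negativity lemma it is zero, so $(X,D)$ is a model. The bound on lengths of extremal rays shows that we can take for $H$ the pullback of $(2d+1)H_\infty$. This establishes (a).

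**4.5.** Let $X,D,H$ be as in 4.4(a). Choose general effective $\mathbb Q$-divisors $H',H''$ which are $\mathbb Q$-linearly equivalent to $H$. For small rational $\varepsilon>0$ put
$$\Delta=D-\varepsilon H+\varepsilon H'.$$
Then $\Delta$ is big, $(X,\Delta+H'')$ is klt, and $\Delta\sim_{\mathbb Q}D$.

By [BCHM10, 1.4.2], the $(K_X+\Delta)$-minimal model program with scaling of $H''$ exists and terminates. It is also a $(K_X+D)$-program, so the pairs $(X,D)$ remain dlt. Since $K_X+D\sim F\ge0$, it ends with $K_X+D$ nef. This divisor is then semiample by [BCHM10, 3.9.2].

Consider one step, with extremal ray $\mathcal R$, and keep the notation $D,F,H$ for the transforms. We have $F\cdot\mathcal R<0$, and the scaling gives $H\cdot\mathcal R>0$. In particular:

(a) *Some component $D_0$ of $D$ satisfies $D_0\cdot\mathcal R>0$.*

The step does not change $X-D$, for the following reasons.

- The contracted curves lie in the support of $F$, hence in $D$.
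- After a flip, the new curves have negative intersection with $H$, so they lie in the new $D$.
- After a divisorial contraction, the image of the contracted divisor lies in the image of $D_0$, which is not contracted.

So the final pair is a model with the same open part as the initial one. By 4.2(a) it satisfies $K_X+D\sim0$. If $M$ is smooth, any crepant projective birational morphism to $M$ is an isomorphism. We have proved 0.3(a).

By [FKX17, Theorem 19], a flip or divisorial contraction of a dlt pair which satisfies (a) changes the dual complex by a collapse. When $M$ is smooth we started from a simple normal crossing compactification. Its dual complex is therefore homotopy equivalent to that of the final pair, which is $S^{d-1}$ by 4.3. The independence of the compactification recalled in 0.2 now gives 0.3(c).
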